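\documentclass[11pt]{elsarticle}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hl}{^{\mathrm{H}}}
\newcommand{\vl}{^{\mathrm{V}}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}

\title{Complex geometry induced by Finsler metrics of constant positive curvature}
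\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, the Finsler metrics of constant flag curvature $1$ on closed simply connected manifolds whose geodesic flow has period $2\pi$. They correspond to an open set of centrally symmetric totally real submanifolds of a complex affine quadric. The correspondence is obtained by slicing the geodesic equation in a complex direction and integrating the resulting decomposition of the tangent bundle. We give three applications:\ every sphere carries an infinite-dimensional family of such metrics, their geodesic flows are all conjugate to the round one, and a geodesically reversible metric of curvature $1$ is projectively flat.
\end{abstract}

\end{frontmatter}


\section{Introduction}

A basic problem of Finsler geometry is to describe its space forms, the closed manifolds of constant flag curvature $K$. When $K \le 0$ the answer is due to Akbar-Zadeh~\cite{AZ88}:\ the metric is Riemannian or locally Minkowskian (see~\cite{LiSh26} for a recent account of related results). When $K=1$ a reversible metric is Riemannian~\cite{KiMi09}, but without reversibility there are other examples, namely the Randers metrics of Katok type~\cite{BRS04}, Bryant's projectively flat metrics~\cite{Br02}, and the deformations of the latter by Killing fields~\cite{FoMa18}. On the $2$-sphere there is an infinite-dimensional supply, which is understood through its relationship with Zoll surfaces~\cite{Br02,LaMe22,LeMa02}. In dimension $n \ge 3$ much less has been known. Bryant~\cite{Br02} showed that the local metrics depend on $n(n-1)$ functions of $n$ variables, whereas all the earlier examples on closed manifolds of which we are aware depend on finitely many constants. Our aim is to decide whether the global problem is rigid or flexible in these dimensions, and to find all its solutions with the period of the round sphere.

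The method bears some resemblance to work of Saunders, Rossi and Prince~\cite{SRP16}. They study second order equations in several independent variables by choosing a direction in the space of those variables. The corresponding `directional slice' determines a decomposition of the tangent bundle of the jet manifold, and the brackets of its summands are expressed by curvature operators generalizing the Jacobi endomorphism. We shall regard a geodesic as a function of $\tau = t+is$, and slice in the complex direction $\p/\p\bar\tau$. The decomposition obtained in this way is an almost complex structure, and when the Jacobi endomorphism is the identity it is integrable.

To describe the outcome, let
\[
Y = \{ z \in \C^{n+1} : z \cdot z = 1 \} \, , \qquad z \cdot w = z_0 w_0 + \cdots + z_n w_n \, ,
\]
and say that a metric of curvature $1$ on a closed simply connected manifold is \emph{periodic} if every geodesic closes after length $2\pi$. Our principal result, Theorem~\ref{Tmain}, is that a periodic metric determines a totally real submanifold $M = -M$ of $Y$, uniquely up to the action of $O(n+1,\C)$. Its geodesics are exactly the curves in $M$ of the form
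\begin{equation}
\label{Eloop}
f(t) = c_0 e^{-it} + c_1 e^{it} + c_2 e^{3it} + c_3 e^{5it} + \cdots \, ,
\end{equation}
so that the submanifold determines the metric. The submanifolds which occur form an open set, and this set contains the real sphere.

We present three applications. The first is a family of metrics of curvature $1$ on $S^n$ parametrized by an arbitrary small vector field on $\RP^n$; it includes metrics which are not real-analytic. The second is that the geodesic flow of a periodic metric is conjugate to that of the round sphere, a result obtained for $n=2$ by Bryant, Foulon, Ivanov, Matveev and Ziller~\cite{BFIMZ}. The third, which does not assume periodicity, extends to all dimensions Bryant's theorem~\cite{Br06} that a geodesically reversible $2$-sphere of curvature $1$ is projectively flat.

Several of our techniques have a history. The use of holomorphic discs with boundary on a deformed $\RP^n \subset \CP^n$, and the recovery of $\CP^n$ by collapsing the boundary of a disc bundle, are due to LeBrun and Mason, for Zoll surfaces~\cite{LeMa02} and for self-dual $4$-manifolds~\cite{LeMa07}. For $n=2$ our correspondence is essentially a combination of their work with Bryant's. The complex structure is a Finslerian version of the adapted structure of~\cite{GuSt91,LeSz91}, whose compactification for Riemannian Zoll metrics was studied by Burns and Leung~\cite{BuLe18}. Its restriction to the space of geodesics is Bryant's K\"ahler structure~\cite{Br02}.

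Two questions are left open. Katok's examples show that a metric of curvature $1$ need not be periodic, and we do not classify the non-periodic ones. Also, although we characterize the submanifolds which occur, we do not describe the boundary of the open set which they form.


\section{Geometric structures for metrics of constant curvature}

We first recall some standard constructions~\cite{BCS00}. Throughout, $M$ is a closed, connected, simply connected manifold of dimension $n \ge 2$. A Finsler metric $F$ on $M$ is smooth away from the zero section, positively homogeneous and strongly convex, and need not be reversible. Let $p : \Sigma \to M$ be its unit sphere bundle, $\Gamma$ the geodesic spray on $\Sigma$, and $\phi_t$ the flow of $\Gamma$. Geodesics have unit speed, and $\gamma_u(t) = p(\phi_t u)$.

For $u \in \Sigma$ let $N_u \subset T_{p(u)}M$ be the hyperplane parallel to the tangent space of the indicatrix at $u$, with the inner product $\langle \, , \rangle$ given by the fundamental tensor. The Hilbert form $\omega$ is the $1$-form on $\Sigma$ with kernel $p_*^{-1}(N)$ and $\omega(\Gamma)=1$. It is a contact form, so that $\Gamma$ is the only vector field satisfying $\omega(\Gamma)=1$ and $\Lie_\Gamma\omega = 0$.

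If $S$ is the vertical endomorphism, the eigendistributions of $\Lie_\Gamma S$ give a decomposition
\[
T\Sigma = \mathcal{H} \oplus \Span\{\Gamma\} \oplus \mathcal{V} \, , \qquad \ker\omega = \mathcal{H} \oplus \mathcal{V} \, .
\]
Each $a \in N$ has a horizontal lift $a\hl \in \mathcal{H}$ and a vertical lift $a\vl \in \mathcal{V}$. The form $d\omega$ vanishes on $\mathcal{H}$ and on $\mathcal{V}$, and $d\omega(a\vl,b\hl) = \langle a,b \rangle$. For a local section $a$ of $N$ we have
\[
[\Gamma, a\vl] = -a\hl + (\nabla a)\vl \, , \qquad [\Gamma, a\hl] = (\nabla a)\hl + (\Phi a)\vl \, ,
\]
where $\nabla$ is the covariant derivative along geodesics, which preserves $\langle \, , \rangle$, and $\Phi$ is the Jacobi endomorphism. Thus $\xi(t) = p_* \phi_{t*}(a\hl + b\vl)$ is the solution of $\nabla^2\xi + \Phi\xi = 0$ with $\xi(0) = a$ and $\nabla\xi(0) = b$.

The flag curvature is $1$ exactly when $\Phi = \id$ on $N$, and we assume this until the end of Section~\ref{Scurv}. Writing $a(t)$ for the parallel transport of $a$, and putting $a^\pm = a\vl \mp i a\hl$, we then have
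\begin{equation}
\label{Eflow}
\xi(t) = \cos t \, a(t) + \sin t \, b(t) \, , \qquad \phi_{t*} a^\pm = e^{\pm it} a(t)^\pm \, .
\end{equation}
The following consequence is well known (see~\cite{BFIMZ,Sh96}).
\begin{lemma}
\label{Lanti}
There is an isometry $\Psi$ of $M$ with $\Psi_* = \phi_\pi$, and $d(x,\Psi x) = \pi$ for every $x$. Each point other than $x$ and $\Psi x$ is reached from $x$ by exactly one geodesic of length less than $\pi$, and this geodesic is minimizing.
\end{lemma}
\begin{proof}
By~\eqref{Eflow} the map $\phi_\pi$ preserves $\mathcal{V}$, so it covers a diffeomorphism $\Psi$. As $\Psi\gamma_u(t) = \gamma_u(t+\pi)$, we have $\Psi_* = \phi_\pi$. The exponential map at $x$ therefore descends to the sphere obtained by collapsing the boundary of the ball of radius $\pi$. It is a local homeomorphism in the open ball, where there are no conjugate points. It is also one at the collapsed point, because $\phi_\pi$ maps $\Sigma_x$ bijectively onto $\Sigma_{\Psi x}$. It is thus a covering, and so a homeomorphism. As no geodesic minimizes beyond length $\pi$, the lemma follows.
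\end{proof}

The metric is periodic exactly when $\Psi^2 = \id$. In that case $P = M/\Psi$ is a manifold, every geodesic is an embedded circle, and the flow is a free action of $S^1 = \R/2\pi\Z$ on $\Sigma$. We let $Q = \Sigma/S^1$ be the manifold of geodesics.


\section{Complex decompositions of the tangent bundle}

For real $\tau$, the vectors whose Jacobi fields vanish at time $\tau$ form the integrable distribution $\phi_{-\tau *}\mathcal{V}$. By~\eqref{Eflow} it consists of the vectors
\begin{equation}
\label{Eslice}
\cos\tau \, a\vl - \sin\tau \, a\hl = \tfrac{1}{2} e^{-i\tau} (a^+ + \zeta a^-) \, , \qquad \zeta = e^{2i\tau} \, .
\end{equation}
We now allow $\tau = t+is$ to be complex, and for any $\zeta \in \C$ we let $\dist_\zeta$ be the complex distribution on $\Sigma$ spanned by the vectors $a^+ + \zeta a^-$.
\begin{lemma}
\label{Linv}
Each $\dist_\zeta$ is involutive, and $\phi_{t*}\dist_\zeta = \dist_{e^{-2it}\zeta}$. If $|\zeta|<1$ then $\dist_\zeta \oplus \bar\dist_\zeta = \ker\omega \otimes \C$.
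\end{lemma}
\begin{proof}
Take a local frame $(a_j)$ of $N$ and put $X_j = a_j^+ + \zeta a_j^-$. The multivector $[X_j,X_k] \wedge X_1 \wedge \cdots \wedge X_{n-1}$ is polynomial in $\zeta$ and vanishes when $|\zeta|=1$, so it vanishes identically. The second statement follows from~\eqref{Eflow}. The third holds because $(1,\zeta)$ and $(\bar\zeta,1)$ are linearly independent.
\end{proof}

Suppose from now on that $F$ is periodic. Let $\D$ be the open unit disc, and let $S^1$ act on $\Sigma \times \bar\D$ by $t \cdot (u,\zeta) = (\phi_t u, e^{-2it}\zeta)$. The distribution $\dist_\zeta \oplus \Span\{\p/\p\bar\zeta\}$ on $\Sigma \times \D$ is invariant. It is involutive, because $X_j$ depends holomorphically on $\zeta$, and its sum with its conjugate is complementary to the orbits. It therefore projects to the bundle $T^{0,1}$ of a complex structure $\J$ on the $2n$-manifold
\[
Z_0 = (\Sigma \times \D)/S^1 \, .
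\]
The discs $\{u\} \times \D$ are holomorphic, and $\{\zeta=0\}$ is a complex hypersurface transverse to them, which we identify with $Q$. Setting $\zeta = e^{-2s}$ identifies $Z_0 \setminus Q$ with $(\Sigma/\Psi) \times (0,\infty)$. The class of $(u,e^{2i\tau})$ is then $(\phi_t u,s)$, and $T^{0,1}$ is spanned by
\begin{equation}
\label{ET01}
L_0 = \Gamma + i \frac{\p}{\p s} \, , \qquad L_a = \cosh s \, a\vl - i \sinh s \, a\hl \, .
\end{equation}
Here $L_0$ is the slice in the direction $2\,\p/\p\bar\tau$.

The boundary of $(\Sigma \times \bar\D)/S^1$ is $\Sigma/\Psi$. Collapsing the fibres of its projection to $P$ gives a compact Hausdorff space $Z = Z_0 \cup P$, on which $s$ is a continuous function with values in $[0,\infty]$.
\begin{prop}
\label{Pext}
The complex structure of $Z_0$ extends to $Z$. The map $\Sigma \times \bar\D \to Z$ is smooth, and $P$ is a smooth totally real submanifold of $Z$, which is real-analytic if $F$ is real-analytic.
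\end{prop}
\begin{proof}
Let $x^j$ be coordinates on a small open set $U \subset M$, and put $y^j = \Gamma x^j$. By Borel's lemma there are smooth functions $z^j$ on $p^{-1}(U) \times [0,\varepsilon)$ whose Taylor series in $s$ are
\begin{equation}
\label{Echart}
\sum_{k \ge 0} \frac{(is)^k}{k!} \Gamma^k x^j = x^j + isy^j + \cdots \, .
\end{equation}
Clearly $L_0 z^j$ vanishes to infinite order at $s=0$. For real $\tau$ the vector~\eqref{Eslice} annihilates $x^j \circ \phi_\tau$. Expanding this identity in powers of $\tau$ and substituting $\tau = is$, we see that $L_a z^j$ also vanishes to infinite order.

We have $\im z = s\tilde y$, where $\tilde y = y + O(s)$ is smooth. If $(r,\theta)$ are polar coordinates for $\im z$, it follows that $(u,s) \mapsto (\re z,\theta,r)$ is smooth up to $s=0$. It restricts there to a diffeomorphism onto $U \times S^{n-1}$, and $\p r/\p s > 0$. After shrinking $U$ and $\varepsilon$ it is therefore a diffeomorphism onto its image. Consequently $z$ descends to a homeomorphism from an open subset of $Z$ to an open subset of $\C^n$. This takes $P$ to $\R^n$ and is a diffeomorphism away from $P$.

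Next,
\[
L_0 \bar z = 2y + O(s) \, , \qquad L_a \bar z = -2is \, a + O(s^2) \, .
\]
As $y, a_1, \ldots, a_{n-1}$ form a basis, the matrix of the derivatives $L\bar z$ has an inverse with at most a simple pole at $s=0$. Hence $T^{0,1}$ is spanned by vector fields $\p/\p\bar z^k + \beta_k^j \, \p/\p z^j$, where the $\beta_k^j$ are smooth in $(\re z,\theta,r)$ and vanish to infinite order at $r=0$. Such functions, extended by zero, are smooth in $z$. The extended almost complex structure is integrable by continuity, and agrees along $\R^n$ with the standard one, so the Newlander--Nirenberg theorem provides holomorphic charts in which $P$ is smooth and totally real. The transition maps between these charts are continuous, and holomorphic off a submanifold of real codimension $n \ge 2$. They are therefore holomorphic.

If $F$ is real-analytic we may take $z$ to be the sum of the series~\eqref{Echart}. Then $\beta = 0$, so that $z$ is itself a holomorphic chart.
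\end{proof}

We note for later use that, as $F(x,y)=1$ on $\Sigma$, formula~\eqref{Echart} gives
\begin{equation}
\label{Es}
s = F(\re z, \im z) + O(|\im z|^2) \, .
\end{equation}


\section{Curvature forms and the projective embedding}
\label{Scurv}

We next identify the complex manifold $Z$. By~\eqref{ET01} we have $\J\Gamma = \p/\p s$ and $\J a\hl = \coth s \, a\vl$, so that $d^c s = -ds \circ \J = -\omega$. For any function $h(s)$ it follows that
\begin{equation}
\label{Eddc}
dd^c h = -d(h'\omega) = h'' \, \omega \wedge ds - h' \, d\omega \, .
\end{equation}
If $W = a\hl + b\vl$ then
\[
-d\omega(W,\J W) = \coth s \, \langle a,a \rangle + \tanh s \, \langle b,b \rangle \, .
\]
Thus $h(s)$ is strictly plurisubharmonic wherever $h'$ and $h''$ are positive. We also see that $s$ is plurisubharmonic on $Z_0 \setminus Q$. As it is continuous and non-negative, and vanishes on $P$, it is plurisubharmonic on $Z \setminus Q$.

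\begin{lemma}
\label{LKO}
There is a biholomorphism from $Z$ to $\CP^n$ which takes $Q$ to the quadric $\{z \cdot z = 0\}$.
\end{lemma}
\begin{proof}
We first show that $\OO(Q)$ is positive. The squared distance from a totally real submanifold is strictly plurisubharmonic near that submanifold. So there are $\delta > 0$ and a smooth function $\rho$ on $Z$, supported in $\{s<1\}$, which is strictly plurisubharmonic on $\{s \le 2\delta\}$. Choose a smooth function $h$ which is constant on $[0,\delta]$, has $h',h''>0$ on $(\delta,\infty)$, and equals $\log(1+e^{4s})$ for $s \ge 1$. For small $\varepsilon>0$ the function $\chi = h(s) + \varepsilon\rho$ is strictly plurisubharmonic on $Z \setminus Q$.

Near $Q$ we have $e^{-\chi} = |\zeta|^2/(1+|\zeta|^2)$. A local holomorphic defining function of $Q$, pulled back to $\Sigma \times \D$, is holomorphic in $\zeta$ with a simple zero, and so is $\zeta$ times a smooth non-vanishing function. Hence $e^{-\chi}$ is the squared norm of the canonical section of $\OO(Q)$ in a smooth Hermitian metric, whose Chern form extends $dd^c\chi/4\pi$. By~\eqref{Eddc}, the pull-back of $dd^c\chi$ to $\Sigma \times \D$ is given near $\zeta = 0$ by
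\[
-d \biggl( \frac{4(\omega + \tfrac{1}{2} \, d\arg\zeta)}{1+|\zeta|^2} \biggr) \, .
\]
At $\zeta=0$ this equals $-4\,d\omega + 4 \, d\re\zeta \wedge d\im\zeta$, which is positive because $\J a\hl = a\vl$ there. So $\OO(Q)$ is positive and $Z$ is projective. We have also shown that $-d\omega$ defines a K\"ahler form on $Q$ in the class $\pi c_1(\OO(Q))|_Q$.

We now compute $c_1(Z)$. The complement $Z \setminus Q$ deformation retracts onto $P$, which is the quotient of a topological sphere by a free involution, so that $H^2(Z \setminus Q;\Q)=0$. As $Q$ is connected, the Thom--Gysin sequence shows that $H^2(Z;\Q)$ is spanned by $[Q]$.

The pull-back of $T^{1,0}Q$ to $\Sigma$ is spanned by the vectors $a^-$. If $(a_j)$ is an orthonormal basis of $N_u$ then $(a_1^- \wedge \cdots \wedge a_{n-1}^-)^{\otimes 2}$ does not depend on its choice. It defines a nowhere zero section on which, by~\eqref{Eflow}, the circle acts with character $e^{-2i(n-1)t}$. The pull-back of the normal bundle of $Q$ has the nowhere zero section $\p/\p\zeta$, with character $e^{-2it}$. Therefore $2c_1(Q) = (n-1)[Q]|_Q$. As $[Q]|_Q \ne 0$, the adjunction formula gives
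\[
2c_1(Z) = (n+1)[Q] \quad \text{in } H^2(Z;\Q) \, .
\]

A small loop around $Q$ is homotopic in $Z \setminus Q$ to a closed geodesic of length $\pi$ in $P$, which generates $\pi_1(P) = \Z_2$. So the map $H^1(Z \setminus Q;\Z_2) \to H^2(Z,Z \setminus Q;\Z_2)$ is onto, and the class $[Q]$ vanishes modulo $2$. By the Lefschetz theorem on $(1,1)$-classes, $[Q] = 2c_1(H)$ for some line bundle $H$. This bundle is ample, and $c_1(Z) = (n+1)c_1(H)$ rationally. The theorem of Kobayashi and Ochiai~\cite{KoOc73} states that a compact complex $n$-manifold with such a line bundle is $\CP^n$. It follows that $H = \OO(1)$, and that $Q$ is a smooth quadric.
\end{proof}

The universal cover of $\CP^n \setminus Q$ is the affine quadric $Y$, with deck transformation $-1$. We may therefore identify $Y$ with $\Sigma \times [0,\infty)$, with the boundary collapsed onto $M$. This gives a totally real embedding $\iota : M \to Y$ satisfying $\iota \circ \Psi = -\iota$. Comparing the Hermitian metric above with the standard one, we see also that
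\begin{equation}
\label{Egrowth}
s - \log|z| \quad \text{is bounded on } Y \, .
\end{equation}

Let $\A$ denote the space of smooth functions on $\R$, scalar or vector valued, with Fourier series of the form~\eqref{Eloop}. Equivalently, $f \in \A$ when $f(t) = e^{-it} g(e^{2it})$ with $g$ holomorphic on $\D$ and smooth on $\bar\D$. The same formula extends $f$ to the upper half-plane.

\begin{theorem}
\label{Temb}
Let $F$ be a periodic metric of flag curvature $1$, and let $\iota : M \to Y$ be the embedding constructed above.
\begin{enumerate}
\item[(a)] A curve $\gamma : \R \to M$ is a geodesic if, and only if, $\iota \circ \gamma \in \A$.
\item[(b)] If $j : M \to Y$ is smooth and $j \circ \gamma \in \A$ for every geodesic $\gamma$, then $j = A \circ \iota$ for some $A \in O(n+1,\C)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $f(\tau) = (\phi_t u,s)$ from the upper half-plane to $Y$ is holomorphic, is smooth up to the boundary, and satisfies $f(\tau+\pi) = -f(\tau)$. By~\eqref{Egrowth} the function $g_u = e^{i\tau}f$ of $\zeta$ is bounded, and bounded away from zero. Thus $\iota \circ \gamma_u \in \A$.

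Conversely, let $f \in \A$ take its values in $\iota(M)$. Its extension satisfies $f \cdot f = 1$, and so maps into $Y$. The function $s(f(\tau)) - \im\tau$ descends to the punctured disc, where it is subharmonic, is bounded above by~\eqref{Egrowth}, and has boundary values zero. It is therefore non-positive. On the other hand~\eqref{Es} gives
\[
s(f(t+i\sigma)) = \sigma F(f'(t)) + O(\sigma^2) \, ,
\]
so that $F(f') \le 1$. But $f(t+\pi) = \Psi f(t)$ is at distance $\pi$ from $f(t)$. So $f$ has unit speed and is minimizing on every interval of length $\pi$. This proves~(a).

For~(b), let $\varphi$ be a component of $j$. Let $\varphi_u(\tau)$ be the extension of $\varphi \circ \gamma_u$, which depends smoothly on $u$ by Cauchy's formula. Define a continuous function on $Y$ by $\tilde\varphi(u,s) = \varphi_u(is)$. As $\tilde\varphi(\phi_t u,s) = \varphi_u(t+is)$, we have $L_0\tilde\varphi = 0$. The function
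\[
\tau \mapsto (\cos\tau \, a\vl - \sin\tau \, a\hl) \, \varphi_u(\tau) \, ,
\]
where the derivative is taken with respect to $u$, is holomorphic and vanishes on the real axis. It therefore vanishes identically, and so $L_a\tilde\varphi=0$. Thus $\tilde\varphi$ is holomorphic off $\iota(M)$, and hence on the whole of $Y$.

Now $\tilde\varphi$ is odd, and it is $O(|z|)$ by~\eqref{Egrowth}. Its extension to $\{z \cdot z \ne 0\}$ as a homogeneous function of degree one is locally bounded in $\C^{n+1}$, and is therefore entire and linear. Hence $j = A \circ \iota$ for some matrix $A$. The identity $Az \cdot Az = 1$ holds on the totally real $n$-manifold $\iota(M)$, and so on $Y$. Thus $A$ is orthogonal.
\end{proof}


\section{The approach by holomorphic loops}

We now start from the submanifold. By a \emph{symmetric submanifold} we shall mean a closed, connected, simply connected, totally real submanifold $M \subset Y$ of dimension $n$ satisfying $M = -M$. For $z \in M$ the space $\T_z = \R z \oplus T_zM$ is a real form of $\C^{n+1}$. A \emph{loop} is an element of $\A$ with values in $M$. We say that a loop $f$ is \emph{regular} if there is a map $\hat E : \bar\D \to GL(n+1,\C)$, smooth on $\bar\D$ and holomorphic on $\D$, such that
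\[
E(t) \, \R^{n+1} = \T_{f(t)} \, , \qquad E(t) = \hat E(e^{2it}) \, .
\]
Finally, $M$ is \emph{admissible} if there are a Finsler metric on $M$, with unit sphere bundle $\Sigma$, and a smooth family of regular loops $f_u$, $u \in \Sigma$, which is invariant under translations of $t$ and satisfies $f_u'(0) = u$. No assumption is made here about the geodesics or the curvature of the metric.

\begin{lemma}
\label{Lreg}
The submanifold $\iota(M)$ of Theorem~\ref{Temb} is admissible.
\end{lemma}
\begin{proof}
We must show that each geodesic $f = e^{-it}g(e^{2it})$ is regular. Let $E_1,\ldots,E_{n-1}$ be a parallel frame of $N$ along $f$. The Jacobi fields $\cos t \, E_j$ and $\sin t \, E_j$ are derivatives of families in $\A$, and so belong to $\A$. Thus $e^{-it}E_j \in \A$, which means that $E_j$ is the boundary value of a holomorphic function $\hat E_j(\zeta)$. Complete the frame by
\[
E_0 = \cos t \, f - \sin t \, f' \, , \qquad E_n = \sin t \, f + \cos t \, f' \, .
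\]
Then $E_0 + iE_n = 2g - 2\zeta g'$ and $E_0 - iE_n = 2g'$ are also holomorphic in $\zeta$, and they span the same space as $g$ and $g'$.

It remains to check that $g$, $g'$ and the $\hat E_j$ span $\C^{n+1}$ at each $\zeta \in \D$. The map $(u,\zeta) \mapsto [g_u(\zeta)]$ is the projection $\Sigma \times \D \to Z_0 \subset \CP^n$, so its differential is surjective on $\ker\omega \oplus T\D$. By~\eqref{Eflow}, the derivative of $g_u(\zeta)$ along a vector in $\ker\omega$ is a complex linear combination of $\hat E_1(\zeta),\ldots,\hat E_{n-1}(\zeta)$. The result follows.
\end{proof}

To go in the other direction we need the infinitesimal variations of a regular loop $f$ in an arbitrary symmetric submanifold. Multiplication by $E$ is an automorphism of $\A$, and the only real elements of $\A$ are the combinations of $\cos t$ and $\sin t$. So the elements $\xi \in \A$ with $\xi(t) \in \T_{f(t)}$ are exactly
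\begin{equation}
\label{Evar}
\xi_{a,b} = E(t)(a\cos t + b\sin t) \, , \qquad a,b \in \R^{n+1} \, .
\end{equation}
One of these is $f$ itself, say $f = \xi_{a_0,b_0}$. Another is $f'$. The coefficient of $e^{-it}$ in $\xi_{a,b}$ is $\tfrac{1}{2}\hat E(0)(a+ib)$, and comparing these coefficients shows that $f' = \xi_{b_0,-a_0}$.

The row vector $f^{\mathsf T}E$ is real and belongs to $\A$. It therefore equals $\lambda\cos t + \mu\sin t$ for some real linear forms $\lambda$ and $\mu$, so that
\begin{equation}
\label{Epair}
f \cdot \xi_{a,b} = \lambda(a)\cos^2 t + \bigl( \lambda(b) + \mu(a) \bigr) \cos t \sin t + \mu(b)\sin^2 t \, .
\end{equation}
From $f \cdot f = 1$ we obtain $\lambda(a_0) = \mu(b_0) = 1$ and $\lambda(b_0) = -\mu(a_0)$. Hence $\lambda$ and $\mu$ are independent on the span of $a_0$ and $b_0$, and
\[
B = \ker\lambda \cap \ker\mu
\]
is a complement to that span, of dimension $n-1$. In particular $\xi \mapsto f \cdot \xi$ maps the space~\eqref{Evar} onto $\mathcal{P} = \Span\{1,\cos 2t,\sin 2t\}$. The kernel of this map consists of the variations tangent to $M$. It has dimension $2n-1$, and is therefore
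\begin{equation}
\label{Etan}
\R f' \oplus \K_f \, , \qquad \K_f = \{ \xi_{a,b} : a,b \in B \} \, .
\end{equation}

\begin{prop}
\label{Pconv}
If $M$ is admissible then the associated metric has flag curvature $1$ and is periodic, and its geodesics are the loops $f_u$.
\end{prop}
\begin{proof}
Identify $u$ with $f = f_u$. By counting dimensions, $T_f\Sigma$ is the space~\eqref{Etan}, and the projection is given by $p_*\xi = \xi(0)$. Let $X$ be the vector field generating translations, so that $X_f = f'$ and $p_*X_f = u$.

As $f'(0) = E(0)b_0$ and $b_0 \notin B$, the vertical vectors are the $\xi_{0,b}$ with $b \in B$. Such a vector changes the initial velocity by $\xi_{0,b}'(0) = E(0)b$. The tangent space to the indicatrix is therefore $N_u = E(0)B$, and so $\ker\omega = p_*^{-1}(N_u) = \K_f$.

For the translated loop $f(t+r)$ we may use the matrix $E(t+r)$, which gives the same space $B$. So translation takes $\K_f$ to $\K_{f(\cdot + r)}$. The flow of $X$ thus preserves $\ker\omega$, and as $\omega(X)=1$ it preserves $\omega$. Hence $X$ is the geodesic spray.

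Finally, let $V(t) = E(t)b$ with $b \in B$. Both $\cos t \, V$ and $\sin t \, V$ are Jacobi fields with values in $N$. Substituting them in the Jacobi equation gives
\[
\nabla V = 0 \, , \qquad \nabla^2 V - V + \Phi V = 0 \, .
\]
As these vectors $V$ fill out $N$, we conclude that $\Phi = \id$.
\end{proof}

By Theorem~\ref{Temb}(b), the inclusion of an admissible submanifold agrees up to $O(n+1,\C)$ with the embedding $\iota$ of its metric. By Theorem~\ref{Temb}(a) the family $f_u$ then consists of all the loops, so that the metric depends only on the submanifold, and congruent submanifolds have isometric metrics. Conversely, by~(b) again, isometric metrics have congruent submanifolds. We show in the Appendix that admissibility is preserved by small perturbations. Collecting these facts, we obtain our main result.

\begin{theorem}
\label{Tmain}
For every $n \ge 2$, the assignment $F \mapsto \iota(M)$ is a bijection from the isometry classes of periodic Finsler metrics of flag curvature $1$ on closed simply connected $n$-manifolds to the $O(n+1,\C)$-orbits of admissible submanifolds of $Y$. The geodesics of the metric are the curves of the form~\eqref{Eloop} lying in the submanifold. The admissible submanifolds form an open subset, in the $C^\infty$ topology, of the set of all symmetric submanifolds. \qed
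\end{theorem}


\section{Examples}

Our first example concerns the metrics near the round one. Great circles belong to $\A$, so the round metric corresponds to the real sphere $S^n \subset Y$, which is therefore admissible. The map $(x,v) \mapsto \sqrt{1+|v|^2}\,x + iv$ identifies $TS^n$ with $Y$. So the symmetric submanifolds near $S^n$ are precisely the graphs
\[
M_v = \bigl\{ \sqrt{1+|v(x)|^2} \, x + iv(x) : x \in S^n \bigr\}
\]
of small tangent vector fields satisfying $v(-x) = -v(x)$, that is, of small vector fields on $\RP^n$.

Suppose that $v$ vanishes on an open set but not identically. Then $M_v$ is not real-analytic, since otherwise $\im z$ would vanish on the whole of it. Combining this with Proposition~\ref{Pext} and Theorem~\ref{Tmain} gives the following result.
\begin{prop}
For every $n \ge 2$, each sufficiently small smooth vector field $v$ on $\RP^n$ determines a periodic Finsler metric $F_v$ of flag curvature $1$ on $S^n$. Two such metrics are isometric only if their graphs lie in the same orbit of the finite-dimensional group $O(n+1,\C)$. If $v \ne 0$ vanishes on an open set then $F_v$ is not isometric to any real-analytic metric. \qed
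\end{prop}
The metrics of Katok and of Bryant, and their deformations by Killing fields, are all real-analytic, so these last metrics are not among them.

We may also compute $F_{\varepsilon v}$ to first order. Let $\gamma(t) = x\cos t + y\sin t$ be a great circle, and let $f = \gamma + \varepsilon\xi + O(\varepsilon^2)$ be a nearby loop in $M_{\varepsilon v}$. Then $\xi \in \A$, $\gamma \cdot \xi = 0$ and $\im\xi = v \circ \gamma$. The coefficient of $e^{-2it}$ in $w = \gamma' \cdot \xi$ is a multiple of that in $\gamma \cdot \xi$, so $w$ has no negative frequencies. Its imaginary part is $b = \gamma' \cdot (v \circ \gamma)$. Hence $\re w' = -\Lambda b$, where $\Lambda e^{ikt} = |k|e^{ikt}$. The projection of $f$ to $S^n$ has Euclidean speed $1 + \varepsilon\re w' + O(\varepsilon^2)$, and its Finslerian speed is $1$. Writing $\Lambda$ as a singular integral, we find that
\[
F_{\varepsilon v}(x,y) = 1 + \frac{\varepsilon}{\pi} \, \mathrm{p.v.} \! \int_{-\pi/2}^{\pi/2} \frac{b(0)-b(t)}{\sin^2 t} \, dt + O(\varepsilon^2) \, .
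\]
The first order term is odd in $y$, in agreement with the rigidity of reversible metrics.

Our second example concerns the geodesic flow. By Lemma~\ref{LKO} and its proof, for any periodic metric $\Sigma$ is a principal circle bundle over the standard projective quadric $Q$. The Hilbert form is a connection on this bundle, and $-d\omega$ is a K\"ahler form in the class $2\pi c_1(\OO(1))|_Q$. The same is true for the round metric. Convex combinations of K\"ahler forms are symplectic, so Moser's argument gives a diffeomorphism of $Q$ taking one curvature form to the other. As $Q$ is simply connected, two circle bundles with connection over $Q$ having the same curvature are isomorphic. We have therefore proved the following.
\begin{prop}
For any periodic metric of flag curvature $1$ there is a diffeomorphism from $\Sigma$ to the unit sphere bundle of the round $S^n$ which preserves the Hilbert forms, and hence conjugates the geodesic flows. \qed
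\end{prop}

For the last example we consider \emph{geodesically reversible} metrics, those for which each geodesic, traversed backwards and reparametrized, is again a geodesic.
\begin{theorem}
Let $F$ be a geodesically reversible metric of flag curvature $1$ on a closed simply connected manifold of dimension $n \ge 2$. Then $F$ is periodic, and there is a diffeomorphism from $M/\Psi$ to $\RP^n$ taking geodesics to projective lines.
\end{theorem}
\begin{proof}
By Lemma~\ref{Lanti}, the geodesic arcs of length $\pi$ from $x$ to $\Psi x$ are embedded and meet only at their ends. When reversed they become geodesic arcs from $\Psi x$ to $x$. At most one of the reversed arcs has length less than $\pi$, by the uniqueness in that lemma. At most one has length greater than $\pi$, because such an arc has $\Psi^2x$ as an interior point. So some reversed arc has length $\pi$, and $\Psi^2x = x$. We may therefore regard $M$ as a submanifold of $Y$, and $P$ as a submanifold of $\CP^n$.

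Let $f = e^{-it}g(e^{2it})$ be a geodesic, and let $\ell$ be a complex linear form with no zeros on $f$. Over $[0,2\pi]$ the winding number of $\ell \circ f$ is $2m-1$, where $m$ is the number of zeros of $\ell \circ g$ in $\D$. The reversed geodesic has the opposite winding number, which must also be at least $-1$. Hence $m \le 1$.

Suppose that $g(\D)$ spanned a space of dimension at least three. We could then choose $\ell$ so that $\ell \circ g$ had two zeros in $\D$ without vanishing identically. These zeros persist under small changes of $\ell$, and almost every $\ell$ has no zeros on the real curve $f$. This is a contradiction, so every geodesic of $P$ lies in a complex projective line.

It follows that projection from a point $[z] \in P$ maps $P \setminus \{[z]\}$ onto the projectivization of a real form of $\C^{n+1}/\C z$, namely the image of $T_zM$. Choose homogeneous coordinates $(w_0,w_1,w'')$, with $w'' \in \C^{n-1}$, in which $[e_0]$ and $[e_1]$ belong to $P$. Let $R_0$ and $R_1$ be the real forms corresponding to these two points, so that $R_0$ contains a nonzero multiple of $e_1$, and $R_1$ contains one of $e_0$. Their images in $\C^{n-1}$ are real forms with the same projectivization, namely the image of $P \cap \{w'' \ne 0\}$, and are therefore proportional. After rescaling $R_1$ and changing the coordinates $w''$ we may assume that both images are $\R^{n-1}$. Replacing each of $w_0$ and $w_1$ by a suitable linear combination of itself and $w''$, we may then arrange that
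\[
R_0 = \{ (w_1,w'') \text{ real} \} \, , \qquad R_1 = \{ (w_0,w'') \text{ real} \} \, .
\]
Every point of $P$ with $w'' \ne 0$ now has real homogeneous coordinates. Such points are dense in $P$, because a totally real $n$-manifold has no open subset contained in a complex line. So $P \subset \RP^n$, and as both are closed connected $n$-manifolds they are equal. Each geodesic lies in the intersection of $\RP^n$ with a complex line, and is therefore a real line.
\end{proof}
Such a metric is thus determined by the position of $\RP^n$ relative to a quadric without real points. These are the data for Bryant's projectively flat examples~\cite{Br02}.


\section*{Appendix: perturbation of loops}

We prove that any symmetric submanifold $M$ close enough to an admissible submanifold $M_0$ is admissible. Let $\Sigma_0$ be the compact manifold of loops in $M_0$. For $k \ge 2$ let $\A^k$ be the completion of $\A$ in the Sobolev norm $H^k$, and let $\mathcal{B}^k$ be the space of $\R^{n+1}$-valued functions of class $H^k$ which change sign under $t \mapsto t+\pi$.

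The set $C(M) = \{ rz : z \in M, \ \tfrac{1}{2} < r < 2 \}$ is a totally real submanifold of $\C^{n+1}$ of dimension $n+1$, with tangent space $\T_z$ at $rz$. For $w$ in a fixed symmetric neighbourhood of $M_0$, let $\nu_M(w)$ be the displacement of $w$ from the nearest point of $C(M)$. This is an odd smooth function of $w$, and it depends continuously on $M$ in the $C^\infty$ topology.

Fix $f_0 \in \Sigma_0$, with matrix $E$. For $f$ near $f_0$ in $\A^k$ put
\[
\Theta_M(f) = \Bigl( \im \bigl( E^{-1}\nu_M(f) \bigr), \ \Pi\re(f \cdot f) \Bigr) \in \mathcal{B}^k \oplus \mathcal{P} \, ,
\]
where $\Pi$ is the orthogonal projection onto $\mathcal{P}$. This is a smooth map of Hilbert spaces, and it depends continuously on $M$ together with all its derivatives. The normal spaces of $C(M)$ near $f_0(t)$ are transverse to $E(t)\R^{n+1}$, so the first component vanishes exactly when $f$ lies in $C(M)$. In that case $f \cdot f$ is real and has only even frequencies, none below $-2$, so that $f \cdot f \in \mathcal{P}$. Thus $f$ lies in $M$ exactly when $\Theta_M(f) = (0,1)$.

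The derivative of $\Theta_{M_0}$ at $f_0$ is
\[
\xi \mapsto \bigl( \im(E^{-1}\xi), \ 2\Pi\re(f_0 \cdot \xi) \bigr) \, .
\]
Its first component is onto, because every element of $\mathcal{B}^k$ is the imaginary part of a function with positive odd frequencies. The kernel of that component is the space~\eqref{Evar}, which the second component maps onto $\mathcal{P}$ by~\eqref{Epair}. So the derivative is surjective, with kernel of dimension $2n-1$.

We now take $k=2$ and apply the implicit function theorem at finitely many points of $\Sigma_0$. It gives $\varepsilon>0$ such that, for $M$ near $M_0$, the elements of $\A^2$ which lie in $M$ and are within distance $\varepsilon$ of $\Sigma_0$ form a compact manifold $\Sigma$. This manifold is a graph over $\Sigma_0$, and tends to $\Sigma_0$ in the $C^\infty$ topology as $M$ tends to $M_0$. Translations are isometries of $\A^2$ preserving $\Sigma_0$, and so they preserve $\Sigma$.

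We use the theorem that a holomorphic map of a half-disc, continuous up to the diameter and taking it into a smooth totally real submanifold, is smooth up to the diameter~\cite{Ch82}. It shows that each $f \in \Sigma$ is smooth. To see that $f$ is regular, consider the operator
\[
\eta \mapsto \im \bigl( E^{-1} (d\nu_M)_f \, \eta \bigr)
\]
from the $\pi$-periodic functions of class $H^2$ with no negative frequencies to the real $\pi$-periodic functions of class $H^2$. For $(M,f) = (M_0,f_0)$ it is surjective, and the columns of $E$ form a basis of its kernel. For nearby $(M,f)$ its kernel therefore has a basis close to those columns. The new basis vectors are tangent to $C(M)$ along $f$, and they form a holomorphic matrix which is invertible on $\bar\D$ by the maximum principle. They are smooth, by the same theorem applied to $(f,\eta)$ and the totally real submanifold $TC(M) \subset \C^{2n+2}$. Thus $f$ is regular.

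We may now repeat the implicit function argument at each $f \in \Sigma$, for every $k$. The resulting manifolds in $\A^k$ are immersed in $\Sigma$ and have the same dimension as $\Sigma$, so that the evaluation map $(f,t) \mapsto f(t)$ is smooth.

Finally, $f \mapsto f'(0)$ maps $\Sigma$ into $TM$. After identifying $M$ with $M_0$ by a diffeomorphism close to the inclusion, this map is $C^2$-close to the embedding of $\Sigma_0$ as the unit sphere bundle of $M_0$. It is therefore an embedding whose image meets each tangent space in a smooth, strongly convex hypersurface enclosing the origin. That image is the unit sphere bundle of a Finsler metric, and so $M$ is admissible. \qed


\end{document}
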